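\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lema}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{obs}[teo]{Remark}
\newtheorem{nota}[teo]{Notation}
\numberwithin{equation}{section}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\gl}{gldim}
\DeclareMathOperator{\fin}{findim}
\DeclareMathOperator{\fidim}{\phi dim}
\DeclareMathOperator{\psidim}{\psi dim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Tot}{Tot}
\newcommand{\DD}{\mathsf D}
\newcommand{\CC}{\mathsf C}
\newcommand{\ZZ}{\mathsf Z}
\newcommand{\NN}{\mathcal N}
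\newcommand{\YY}{\mathcal Y}
\newcommand{\PP}{\mathcal P}
\newcommand{\Lt}{\otimes^{\mathbf L}}

\title{One-sided Gorenstein algebras and Igusa-Todorov functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Over every field we construct a finite dimensional algebra whose selfinjective dimension is at most $8$ on one side and infinite on the other. This disproves the Gorenstein symmetry conjecture. For each $n\geq 8$ we then obtain an algebra of selfinjective dimension $n$ whose $\phi$-dimension is at most $9$ and whose $\psi$-dimension is at most $17$, while both are infinite for the opposite algebra.
\end{abstract}

\section{Introduction}

The Igusa-Todorov functions $\phi$ and $\psi$ \cite{IT} attach an integer to each finitely generated module over an Artin algebra $A$. They were designed to bound the finitistic dimension, and their suprema satisfy $\fin(A)\leq\fidim(A)\leq\psidim(A)$. Lanzilotta and Mata \cite{LM} compared these numbers with the injective dimension $\id(A)$ of the regular module. If $\id(A)=n<\infty$, all three are at most $n$. If $\id(A^{op})$ is finite as well, that is, if $A$ is Gorenstein, all three equal $n$, both for $A$ and for $A^{op}$.

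This leaves two questions. Does the first statement apply to any algebra not covered by the second? The Gorenstein symmetry conjecture (\cite{AR}, \cite[Conjecture 13]{ARS}) predicts that it does not. If it does, are the equalities still true? We answer both questions.

It is known that the $\phi$-dimension can be infinite \cite{BM1,HI} and that it is not left-right symmetric \cite{BM2}; see the survey \cite{BLM}. Counterexamples to the little finitistic dimension conjecture and to the Auslander-Reiten, Tachikawa and Nakayama conjectures have recently been announced in \cite{OAI}; we do not use them. The closest result to ours is due to Shaul \cite{Sh}. He showed, using a trivial extension, that Gorenstein symmetry fails for noetherian rings, but his rings are not artinian. The preprint \cite{Li} claims a proof of the conjecture for Artin algebras, and Remark \ref{li} points out a step of that argument which fails.

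Section 2 contains the notation and the background. In section 3 we work with dg algebras over a prime field that have a bimodule resolution of length four with zero Euler form. We call them balanced (Definition \ref{balanced}), and we prove the following analogue of Higman's embedding theorem \cite{Hi}. The precise statement is Theorem \ref{universal}.

\medskip
\noindent\underline{\bf Theorem A}: There is a balanced dg algebra $U$ such that, over the algebraic closure of the ground field, the derived category of every balanced dg algebra embeds fully faithfully in that of $U$.
\medskip

In section 4 we embed the derived category of $U$ in that of a finite dimensional algebra, and then use Theorem A to map the latter back to $U$. The resulting endofunctor is fully faithful on its eventual image and is not invertible there. The associated trivial extension gives our main result.

\medskip
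\noindent\underline{\bf Theorem B}: Over every field there is a finite dimensional algebra $A$ with
$$\id(A)\leq 8\qquad\text{and}\qquad \id(A^{op})=\infty.$$

So the bound of \cite{LM} does reach beyond Gorenstein algebras. Outside that class the equalities fail by an arbitrarily large amount, and the symmetry fails too.

\medskip
\noindent\underline{\bf Theorem C}: Over every field and for every $n\geq 8$ there is a finite dimensional algebra $A$ with $\id(A)=n$ such that:
\begin{enumerate}
\item $\fin(A)\leq\fidim(A)\leq 9$ and $\psidim(A)\leq 17$.
\item $\fin(A^{op})=\fidim(A^{op})=\psidim(A^{op})=\id(A^{op})=\infty$.
\end{enumerate}

Our algebras are very large and we do not write down their quivers. Since Gorenstein symmetry holds when $\id(A)\leq 1$ \cite{AR}, the least selfinjective dimension of a counterexample lies between $2$ and $8$. We do not determine it.

\section{Preliminaries}

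Modules are left modules unless stated otherwise, and $\id(A)$ is the injective dimension of ${}_AA$. The paper \cite{LM} uses right modules; one translates by taking opposite algebras. Complexes are graded homologically, except for $\RHom$, which is graded cohomologically. We write $\DD(T)$ for the derived category of a dg algebra $T$.

\subsection{Igusa-Todorov functions}

Let $K_0(A)$ be the free abelian group on the isomorphism classes of finitely generated indecomposable nonprojective modules, with the endomorphism $\Omega$ induced by syzygies. Then $\phi(M)$ is the least $l$ such that $\ker\Omega^l$ and $\ker\Omega^j$ have the same intersection with the subgroup generated by the summands of $M$, for all $j\geq l$. To obtain $\psi(M)$ one adds to $\phi(M)$ the largest finite projective dimension of a summand of $\Omega^{\phi(M)}M$.

\begin{prop}\label{it}
Let $A$ be an Artin algebra and $M$ a finitely generated module.
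\begin{enumerate}
\item {\rm\cite{IT}} If $\pd M<\infty$, then $\phi(M)=\psi(M)=\pd M$.
\item {\rm\cite{HLM}} $\phi(M)\leq\phi(\Omega M)+1$ and $\psi(M)\leq\psi(\Omega M)+1$.
\item {\rm\cite[Corollary B]{LM}} If $\id(A)=n<\infty$, then $\phi(M)\leq\psi(M)\leq n$.
\end{enumerate}
\end{prop}

\subsection{Trivial extensions}

Let $E$ be a finite dimensional algebra of finite global dimension, $C$ a finite dimensional bimodule and $F=C\Lt_E-$. For $a\geq0$ the functor $F$ induces a morphism of complexes of $E$-modules
$$\Theta^a:\RHom_E(F^aE,E)\longrightarrow\RHom_E(F^{a+1}E,FE).$$
We need the following result of Minamoto and Yamaura, in which $\id 0=-\infty$.

\begin{teo}[{\cite[Theorems 1.1 and 1.3]{MY}}]\label{my}
For the trivial extension $A=E\ltimes C$,
$$\id(A)=\sup\{\id_EC,\ \id_E(\cone\Theta^a)+a+1\ :\ a\geq0\}.$$
It is finite if and only if $\Theta^a$ is an isomorphism for all large $a$.
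\end{teo}

\subsection{Dg algebras and cell bimodules}

From here to the end of section 3, $k$ is a prime field. A dg algebra $T$ is concentrated in degrees $\geq0$. It comes with finitely many orthogonal idempotents $1_u$ with sum $1$, indexed by its vertices. We also view $T$ as a dg category with $T(u,v)=1_vT1_u$, and we write $M_u=1_uM$ and $T^e=T\otimes T^{op}$.

We call $T$ \textbf{directed} if it is finite dimensional in each degree, $T(u,u)=k$, and the vertices can be ordered so that $T(u,v)=0$ for $u>v$. Its simple modules are denoted by $k_u$. A \textbf{directed algebra} is a directed dg algebra concentrated in degree $0$.

\begin{defi}
A \textbf{presentation} is a dg algebra obtained from its vertices by freely adjoining finitely many arrows of degrees $0,1,2,3$. For a presentation $R$ with one vertex we put $\chi(R)=1-\sum_a(-1)^{|a|}$, where $a$ runs through the arrows.
\end{defi}

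A \textbf{cell} $u\to v$ of degree $i$ is the bimodule $(T1_v\otimes 1_uT)[i]$. A \textbf{cell bimodule} is a finite iterated extension of cells, and cell right modules are defined likewise. In $\DD(T^e)$, every map from a cell bimodule with cells in degrees $\leq i$ to a bimodule without homology in degrees $\leq i$ is zero.

If $T$ is obtained from $S$ by adjoining finitely many arrows, the standard exact sequence for a tensor algebra shows that
\begin{equation}\label{cells}
\cone(T\Lt_ST\to T)\text{ has one cell $u\to v$ of degree $|a|+1$ for each new arrow $a:u\to v$.}
\end{equation}
The boundary of the cell of $a$ is obtained from $da$ by the Leibniz rule. In particular, a presentation has a \emph{standard resolution}, made of these cells and one cell of degree $0$ for each vertex.

\begin{defi}
A functor $\Phi=X\Lt_T-:\DD(T)\to\DD(S)$, with $X$ a dg bimodule, is \textbf{flat} if each $1_uX$ is quasi-isomorphic to a finite sum of right modules $1_vT$. An \textbf{embedding} is a fully faithful flat functor.
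\end{defi}

Flat functors compose, and they preserve the property of having finite dimensional homology concentrated in degree $0$. If $S$ is a presentation, it is cofibrant, so we may assume that each $1_uX$ is equal to such a sum (see \cite{To}). Then $\Phi$ is described by one matrix over $T$ for each arrow of $S$.

A flat functor has the left adjoint $X^\vee\Lt_S-$, where $X^\vee=\RHom_{T^{op}}(X,T)$. Put
$$\CC(\Phi)=X^\vee\Lt_SX,\qquad \ZZ(\Phi)=\cone(\CC(\Phi)\to T).$$
Then $\Phi$ is an embedding if and only if $\ZZ(\Phi)=0$, and
\begin{equation}\label{hom}
\RHom_{T^e}(\CC(\Phi),\Hom_k(M,N))=\RHom_S(\Phi M,\Phi N).
\end{equation}
For restriction along a morphism $\varphi:S\to T$ we write $\CC(\varphi)$ and $\ZZ(\varphi)$. As usual, $\varphi$ is a \emph{homological epimorphism} if $\ZZ(\varphi)=0$.

\begin{lema}\label{hurewicz}
Let $\varphi:R\to T$ be a morphism of dg algebras, where $R$ has one vertex.
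\begin{enumerate}
\item Suppose that $H_0\varphi$ is onto and $\cone\varphi$ has no homology below degree $i$. Then $\ZZ(\varphi)$ has no homology below degree $i+1$, and the natural map $H_i(\cone\varphi)\to H_{i+1}\ZZ(\varphi)$ is onto. It is bijective if $H_0\varphi$ is bijective.
\item Represent a class in $H_i(\cone\varphi)$ by a cycle $s\in R_{i-1}$ and an element $t\in T_i$ with $dt=\varphi(s)$. Adjoining an arrow $a$ with $da=s$ and $\varphi(a)=t$ replaces $\ZZ(\varphi)$ by the cone of the map $T^e[i+1]\to\ZZ(\varphi)$ defined by the image of this class.
\end{enumerate}
\end{lema}

\begin{proof}
The multiplication $T\Lt_RT\to T$ is split by $t\mapsto t\otimes1$. Hence $\ZZ(\varphi)\cong T\Lt_R\cone(\varphi)[1]$ as left modules. In (1), its lowest homology is $H_0T\otimes_{H_0R}H_i(\cone\varphi)$, which gives the claims. Part (2) is the base change of \eqref{cells} to $T$.
\end{proof}

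\begin{defi}\label{balanced}
A dg algebra $T$ is \textbf{balanced} if:
\begin{itemize}
\item $H_0T$ is finitely presented and has a nonzero finite dimensional module.
\item $T$ is quasi-isomorphic to a cell bimodule with cells in degrees $0,\dots,4$ that has equally many even and odd cells $u\to v$, for all $u$ and $v$.
\end{itemize}
\end{defi}

\begin{obs}\label{euler}
Let $T$ be balanced and let $R\to T$ be a homological epimorphism from a presentation with one vertex. Then $\chi(R)=0$, so $R$ is balanced. Indeed, let $M$ be a nonzero finite dimensional $H_0T$-module. The Euler characteristic of $\RHom_T(M,M)=\RHom_R(M,M)$ is both $0$ and $\chi(R)(\dim M)^2$.
\end{obs}

\begin{defi}
Let $K=k\langle e,f,\rho\rangle$, with $|e|=|f|=0$, $|\rho|=1$ and $d\rho=fe$. It is balanced. A morphism $K\to T$ defines, for each dg $T$-module $M$, the total complex
$$\Sigma(M)=\Tot(M\xrightarrow{e}M\xrightarrow{f}M),$$
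formed with the homotopy $\rho$. We call the right module $\Sigma=\Sigma(T)$ a \textbf{triple} over $T$.
\end{defi}

Triples are the right modules built from one copy of $T$ in each of the degrees $0,1,2$. We consider them up to quasi-isomorphism, so they can be transported along quasi-isomorphisms of dg algebras in either direction.

\section{A universal balanced dg algebra}

\subsection{Balanced presentations}

The first proof is Wall's argument on finiteness of CW-complexes \cite{Wa}. A version for dg categories is due to Efimov \cite{Ef}. We need control of the degrees.

\begin{prop}\label{wall}
Every balanced dg algebra $T$ admits a quasi-isomorphism $R\to T$ from a balanced presentation with one vertex.
\end{prop}

\begin{proof}
A finite presentation of $H_0T$ gives $\varphi:R\to T$, with arrows in degrees $0$ and $1$, such that $H_0\varphi$ is bijective. The bimodule $Z=\ZZ(\varphi)$ is perfect, so its lowest homology is finitely generated over $H_0T^e$. By Lemma \ref{hurewicz} we can adjoin finitely many arrows of degree $1$, and then of degree $2$, so that $Z$ has no homology below degree $4$.

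Now $Z$ has cells in degrees $\leq4$. Choose a map $(T^e)^m[4]\to Z$ which is onto on $H_4$. Its cone has no homology in degrees $\leq4$, so the map splits. Thus $H_4Z$ is a projective $H_0T^e$-module, and it is the only homology of the finite complex of projectives $H_0T^e\Lt_{T^e}Z$. The cells of $T$ cancel in the Euler characteristic of this complex, and those of $\CC(\varphi)$ are free. Therefore $H_4Z$ is stably free.

Adjoining an arrow of degree $2$ with $da=0$ and $\varphi(a)=0$ adds a summand $T^e[4]$ to $Z$. So we may assume that $H_4Z$ is free, and then $Z\cong(T^e)^{m'}[4]$. Adjoin arrows of degree $3$ along a basis. Then $Z=0$, and $\varphi$ is a quasi-isomorphism by Lemma \ref{hurewicz}(1). Remark \ref{euler} shows that $R$ is balanced.
\end{proof}

A directed algebra is never balanced. We can repair this at the price of restricting the first argument of $\Hom$.

\begin{defi}
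A \textbf{test set} for a directed algebra $D$ is a finite set $\YY$ of complexes of finitely generated projective right modules, in degrees $0,1,2$, whose classes generate the Grothendieck group of projective right modules. We write $\YY^\perp$ for the class of $M\in\DD(D)$ such that $Y\otimes_DM$ is acyclic for all $Y\in\YY$.
\end{defi}

\begin{lema}\label{balancing}
Let $D$ be a directed algebra with $\gl D\leq4$, and let $\YY$ be a test set. There are a balanced presentation $T$ and a morphism $T\to D$, bijective on vertices, such that every triple over $D$ lifts to $T$ and
$$\RHom_D(M,N)\xrightarrow{\ \sim\ }\RHom_T(M,N)\qquad\text{for all }M\in\YY^\perp,\ N\in\DD(D).$$
\end{lema}

\begin{proof}
Let $T_0\to D$ be the minimal model. Its arrows $u\to v$ of degree $i$ correspond to a basis of $\Tor^D_{i+1}(k_v,k_u)$, so $T_0$ is a presentation. Lift each $Y\in\YY$ to a cell right $T_0$-module $\hat Y$ with the same cells.

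For a vertex $v$, let $\gamma_v$ be the sum of the classes $(-1)^i[1_uD]$ over all cells $u\to v$ of the standard resolution, where $i$ is the degree of the cell. Freely adjoining the bimodule $T_01_v\otimes\hat Y[s]$, with $s\in\{0,1\}$, adds arrows of degrees $\leq3$. It changes $\gamma_v$ by $-(-1)^s[Y]$ and does not change the other $\gamma_w$. Since the classes $[Y]$ generate, finitely many such steps make all $\gamma_v$ zero.

Let $T$ be the result, and send the new arrows to $0$ in $D$. Triples lift already to $T_0$. By \eqref{cells}, the cone of $\RHom_T(M,N)\to\RHom_{T_0}(M,N)=\RHom_D(M,N)$ is a sum of shifts of complexes $\Hom_k(Y\otimes_DM,N_v)$. These are acyclic for $M\in\YY^\perp$.
\end{proof}

\subsection{From presentations to directed algebras}

\begin{nota}
Let $\NN_r$ be the radical square zero algebra of the quiver $w_r\to\dots\to w_0$. Its modules are the complexes of vector spaces in degrees $0,\dots,r$. Let $D$ be a directed algebra and $Y$ a complex of finitely generated projective right $D$-modules in these degrees. Then $Y$ is an $(\NN_r,D)$-bimodule, and we denote the corresponding triangular matrix algebra by $D[Y]$. A $D[Y]$-module consists of a $D$-module $M$, an $\NN_r$-module $W$ and a chain map $Y\otimes_DM\to W$.
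\end{nota}

Induction from $D$ to $D[Y]$ is exact, and the kernel of $(M,Y\otimes_DM)\to(M,0)$ is an $\NN_r$-module. Hence
\begin{equation}\label{gldim}
\gl D[Y]\leq\max\{\gl D,\ r+1\}.
\end{equation}

Directed dg categories were embedded in derived categories of varieties by Orlov \cite{Or}. The second step of the next proof is an algebraic variant which preserves the dimension.

\begin{prop}\label{compact}
Let $R$ be a presentation with one vertex and $\Sigma$ a triple over $R$. There are a directed algebra $D$ with $\gl D\leq4$, an embedding $J:\DD(R)\to\DD(D)$ and a test set $\YY$ such that:
\begin{enumerate}
\item If $\Sigma(M)$ is acyclic, then $JM\in\YY^\perp$.
\item $D$ contains $\NN_2$ as a full subcategory. The three components of $JR$ at its vertices are quasi-isomorphic to $R$, and their total complex is quasi-isomorphic to $\Sigma$, as right $R$-modules.
\end{enumerate}
\end{prop}

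\begin{proof}
\emph{Step 1: a directed dg algebra.} Give the arrows of $R$ positive integer weights $\omega(a)$, and let $R_{\leq i}$ be the span of the words of weight $\leq i$. Choosing the weights in order of increasing degree, we can arrange the following for some $m\geq1$ and $n\geq2m$:
\begin{itemize}
\item $da\in R_{\leq\omega(a)}$ and $\omega(a)\leq n$ for every arrow, and $\omega(a)=n$ if $|a|=3$.
\item The elements defining $\Sigma$ satisfy $e,f\in R_{\leq m}$ and $\rho\in R_{\leq2m}$.
\end{itemize}
Let $\Lambda$ have vertices $0,\dots,n$ and $\Lambda(i,j)=R_{\leq j-i}$. The functor $M\mapsto(M,\dots,M)$ from $\DD(R)$ to $\DD(\Lambda)$ is flat.

The Rees algebra $\tilde R=\bigoplus_iR_{\leq i}t^i$ is free over $k[t]$ on the elements $at^{\omega(a)}$. Its standard resolution over $k[t]$ is built from copies of $\tilde R\otimes_{k[t]}\tilde R$. It yields a resolution of $\Lambda$ built from $\Pi_0$ and the $\Pi_{\omega(a)}[|a|+1]$, where
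$$\Pi_w(i,j)=(\tilde R\otimes_{k[t]}\tilde R)_{j-i-w}.$$
The Koszul complex of $t\otimes1-1\otimes t$ resolves $\Pi_w$ by cells $l\to l+w$ of degree $0$, for $0\leq l\leq n-w$, and cells $l\to l+w+1$ of degree $1$, for $0\leq l<n-w$. The latter are absent if $w=n$. So $\Lambda$ has a resolution with cells in degrees $\leq4$.

After base change to $R$, the resolution of $\Pi_w$ becomes the chain complex of a subdivided interval with coefficients in $R^e$, which is quasi-isomorphic to $R^e$. Thus setting $t=1$ identifies the base change of our resolution with the standard resolution of $R$. Hence $\DD(R)\to\DD(\Lambda)$ is an embedding.

\emph{Step 2: removing the differential.} Let $\Lambda$ be any finite dimensional directed dg algebra with $\Tor_i^\Lambda(k_v,k_u)=0$ for $i>4$. We claim that there are a directed algebra $D_0$ with $\gl D_0\leq4$ and an embedding $I=X\Lt_\Lambda-:\DD(\Lambda)\to\DD(D_0)$ with the following property. The vertices of $D_0$ are those of $\Lambda$, for which $1_uX\simeq1_u\Lambda$, and some new ones, for which $1_uX\simeq0$.

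First we note a consequence of the claim. Let $Y$ be a right dg $\Lambda$-module with finite dimensional homology, such that each $Y\Lt_\Lambda k_u$ has homology only in degrees $0,\dots,r$. Then $Y$ has a \emph{lift}: a complex $\tilde Y$ of finitely generated projective right $D_0$-modules in degrees $0,\dots,r$ with $\tilde Y\otimes_{D_0}X\simeq Y$. To see this, take the minimal projective resolution of $Y\Lt_\Lambda X^\vee$. Its tensor product with $X$ is $Y$, because $I$ is an embedding. For an old vertex $u$ we have $Ik_u=k_u$, so $1_uD_0$ occurs in degree $i$ with multiplicity $\dim H_i(Y\Lt_\Lambda k_u)$. The terms outside the degrees $0,\dots,r$ therefore involve only new vertices, and we delete them.

We prove the claim by induction on the number of vertices. Remove the last vertex $v$ to obtain $\Lambda'$, with $D_0'$ and $I'$ given by induction. A $\Lambda$-module consists of a $\Lambda'$-module $M'$, a complex $M_v$ and a map $Y\otimes_{\Lambda'} M'\to M_v$, where $Y=1_v\Lambda(1-1_v)$. Since $H_i(Y\Lt_{\Lambda'}k_u)=\Tor^\Lambda_{i+1}(k_v,k_u)$, there is a lift $\tilde Y$ in degrees $0,\dots,3$. Put $D_0=D_0'[\tilde Y]$ and identify $v$ with $w_0$. By \eqref{gldim}, $\gl D_0\leq4$.

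Let $\mathcal I$ be the minimal injective resolution of the $\NN_3$-module $k_{w_0}$. The functor $V\mapsto V\otimes\mathcal I$ is right adjoint to $\Tot$ and is fully faithful on derived categories. Define $IM=(I'M',M_v\otimes\mathcal I)$, with the structure map given by adjunction. Both $\RHom_\Lambda(M,N)$ and $\RHom_{D_0}(IM,IN)$ are the homotopy fibre of
$$\RHom_{\Lambda'}(M',N')\oplus\Hom_k(M_v,N_v)\longrightarrow\Hom_k(Y\Lt_{\Lambda'}M',N_v).$$
This proves the claim.

\emph{Step 3: the test set.} Apply Step 2 to the algebra $\Lambda$ of Step 1. The triple $\Sigma$ comes from a right $\Lambda$-module with three cells, at the vertices $0,m,2m$. Let $\tilde\Sigma$ be its lift. Each term of $\tilde\Sigma$ contains exactly one indecomposable projective at an old vertex. Put $D=D_0[\tilde\Sigma]$, and let $J$ be the composite of the two embeddings above with induction to $D$. Then (2) holds.

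Let $\YY$ consist of the projectives at the new vertices of $D_0$, the lifts of the cones of $t:1_i\Lambda\to1_{i+1}\Lambda$, the complex $\tilde\Sigma$, and the three complexes $\tilde\Sigma_i\to1_{w_i}D$. Then (1) holds. Modulo the first two families, all old vertices have the same class, and this class is $[\tilde\Sigma]$. The last family accounts for the vertices $w_i$. So $\YY$ is a test set.
\end{proof}

\subsection{Extension groups in low degrees}

Our aim here is a single presentation which reproduces the low extension groups of all directed algebras. We cut an algebra into pieces of bounded size, and we tell isomorphic pieces apart by means of the following modules.

\begin{lema}\label{labels}
There is a directed algebra $\Gamma$ with a vertex $o$ that has, for every $n$, modules $L_1,\dots,L_n$ with
$$\dim(L_i)_o=1,\qquad \dim\Hom(L_i,L_j)=\delta_{ij},\qquad \Ext^q(L_i,L_j)=0\ \ (1\leq q\leq4).$$
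\end{lema}

\begin{proof}
The bundle $\mathcal G=\bigoplus_{0\leq a,b\leq5}\mathcal O(-a,-b)$ on $\mathbb P^5\times\mathbb P^5$ is tilting \cite{Be}. Let $\Gamma_0=\End(\mathcal G)^{op}$. The line bundles $\mathcal O(i,n-i)$ correspond to $\Gamma_0$-modules. Their extension groups are $H^q(\mathcal O(j-i,i-j))$. These are concentrated in degree $5$ if $i\neq j$, and they reduce to $k$ in degree $0$ if $i=j$.

Form $\Gamma$ by adding a last vertex $o$, where $1_o\Gamma(1-1_o)$ is the fibre of $\mathcal G$ at a rational point. Derived induction from $\Gamma_0$ to $\Gamma$ is fully faithful, and it places at $o$ the derived fibre of the corresponding sheaf. For a line bundle this fibre is $k$. So the induced modules have the required properties.
\end{proof}

The next proof uses two published facts.

\begin{itemize}
\item[(S)] Let $k=\mathbb F_p$. Among functors from finite dimensional vector spaces to vector spaces, the identity functor has a resolution whose terms are finite sums of the functors $V\mapsto k[V^m]$. This is Schwartz's lemma \cite[\S10]{FLS}. It also follows from the noetherianity theorem of \cite{SS}.

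\item[(Q)] For an abelian group $L$, Mac Lane's complex $\mathsf Q(L)$ has in degree $n$ the basis of cubes $x:\{0,1\}^n\to L$, modulo the degenerate ones. These are the zero cube and the cubes supported on a facet or on a diagonal $\epsilon_i=\epsilon_{i+1}$. The differential is a signed sum of $3n$ faces: the restrictions to two opposite facets, and their sum. A bilinear product induces the chain map given by $(xy)(\epsilon,\epsilon')=x(\epsilon)y(\epsilon')$, compatibly with associativity \cite[\S13.2]{Lo}. The same formulas define a complex for each functor $G$ from finite pointed sets to vector spaces with $G(*)=0$, using $G(\{0,1\}^n_+)$ in place of the span of the cubes. Its homology is the stable homotopy $\pi_i^{st}G=\operatorname{colim}_n\pi_{i+n}G(S^n)$; see \cite{Pi} and \cite{Ri}.
\end{itemize}

\begin{lema}\label{local}
There are an integer $b$ and a finite set $\Xi\subset k$ with the following property. Let $D$ be a directed algebra containing $\NN_2$ as a full subcategory. Then there are a quasi-isomorphism $\tilde D\to D$ from a directed dg algebra with the same vertices, and a finite set $\PP$ of dg subcategories of $\tilde D$, such that:
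\begin{enumerate}
\item One member of $\PP$ maps isomorphically onto $\NN_2$.
\item Each $c\in\PP$ has a basis of at most $b$ homogeneous morphisms of degrees $\leq5$, including its identities. In these bases the differentials, the compositions and the inclusions between members of $\PP$ have coefficients in $\Xi$.
\item For all $u,v$, the map
$$\RHom_D(k_u,k_v)\longrightarrow\operatorname*{holim}_\sigma\RHom_{\max\sigma}(k_u,k_v)$$
is bijective on cohomology in degrees $\leq4$. Here $\sigma$ runs through the poset of nonempty chains in $\PP$.
\end{enumerate}
\end{lema}

\begin{proof}
The complex $\RHom_c(k_u,k_v)$ is dual to the bar complex
$$\operatorname{Bar}(c)=\bigoplus_{u=u_0<\dots<u_r=v}c(u_{r-1},u_r)\otimes\dots\otimes c(u_0,u_1)[r],$$
where the $u_i$ are objects of $c$. For $c_0\in\PP$, consider the diagram on $\PP\cup\{\tilde D\}$ whose value is $k$ when $c\supseteq c_0$ and $0$ otherwise. Call a direct sum of such diagrams \emph{principal}.

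The poset of chains with $\max\sigma\supseteq c_0$ is contractible. Indeed, discarding the members that do not contain $c_0$ retracts it onto the poset of chains of $\PP_{\geq c_0}$, which has a least element. So $\operatorname{hocolim}_\sigma V(\max\sigma)\to V(\tilde D)$ is a quasi-isomorphism for every principal diagram $V$.

Suppose that each $\operatorname{Bar}_i$ with $i\leq5$ has a resolution whose terms of index $\leq5$ are principal. Then the cone of $\operatorname{hocolim}_\sigma\operatorname{Bar}(\max\sigma)\to\operatorname{Bar}(\tilde D)$ has no homology in degrees $\leq5$, and (3) follows. We now arrange this.

\emph{Characteristic $p$.} Take $\tilde D=D$ and $\Xi=k$, and let $\PP$ consist of all nonempty linear subcategories of dimension $\leq b$. Splitting off the values at $0$ in (S), we resolve the identity functor by finite sums of the functors $k[V^m]/k[0]$. Apply this resolution to each tensor factor of $\operatorname{Bar}_i$.

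For $i\leq5$, the resulting terms of index $\leq5$ have bases indexed by tuples of at most $m_0$ morphisms, where $m_0$ is independent of $D$. Such a tuple lies in $c$ exactly when $c$ contains the subcategory it generates. As $D$ is directed, this subcategory has dimension at most $2m_0+2^{m_0}$. So these terms are principal for a large $b$ independent of $D$.

\emph{Characteristic $0$.} For $u<v$, choose full lattices $L_{uv}\subset D(u,v)$ which are closed under composition and contain the arrows of $\NN_2$. Choose a basis of each lattice. The \emph{mass} of a cube is the sum of the $\ell^1$-norms of its values. Faces do not increase the mass, and the mass of a product is at most a constant times the product of the masses.

Let $\tilde D(u,v)\subset\mathsf Q(L_{uv})\otimes k$ be spanned by the cubes of mass $\leq m_{uv}$. If the bounds $m_{uv}\geq2$ are large and grow fast enough with $v-u$, this defines a directed dg algebra containing a copy of $\NN_2$. It has a morphism to $D$ which sends a $0$-cube to its value.

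We check that this is a quasi-isomorphism. Write $L_{uv}=\mathbb Z^d$. For a finite pointed set $S$, let $G_m(S)$ be spanned by the maps $S\setminus\{*\}\to\mathbb Z^d$ of mass $\leq m$, modulo the zero map. By (Q), the homology of $\tilde D(u,v)$ is $\pi^{st}_*G_{m_{uv}}$. The quotient $G_m/G_{m-1}$ is the degree $m$ part of the functor
$$S\longmapsto k[x_{si},y_{si}]/(x_{si}y_{si}),\qquad s\in S\setminus\{*\},\ 1\leq i\leq d.$$
Put $t(S)=k[S]/k[*]$. The Koszul complex resolves $G_m/G_{m-1}$ by the functors $\bigwedge^j(t^{\oplus d})\otimes\operatorname{Sym}^{m-2j}(t^{\oplus2d})$, and these are summands of sums of copies of $t^{\otimes(m-j)}$. Since $\pi_*t^{\otimes q}(S^n)=\tilde H_*(S^{nq};k)$, the stable homotopy of $t^{\otimes q}$ vanishes for $q\geq2$. Only $(m,j)=(1,0)$ and $(2,1)$ contribute.

So $\tilde D(u,v)$ has the homology of a complex $k^d\to k^{2d}$ in degrees $1$ and $0$, and its $H_0$ is spanned by the basis vectors of $\mathbb Z^d$ and their negatives. For a basis vector $x$, the sum $[x]+[-x]$ is the boundary, up to sign, of a cube of mass $2$. Hence $\dim H_0\leq d$. It follows that $H_1=0$ and that $H_0$ maps isomorphically onto $D(u,v)$.

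Let $\PP$ consist of the nonempty dg subcategories spanned by at most $b$ identities and cubes of degrees $\leq5$. Their structure constants are integers of absolute value $\leq15$. A basis element of $\operatorname{Bar}_i$, with $i\leq5$, is a tuple of composable cubes. The identities involved and the products of iterated faces of consecutive cubes span a dg subcategory of bounded dimension. So for a large $b$ independent of $D$, some member of $\PP$ contains the tuple, and by taking intersections there is a least one. Thus $\operatorname{Bar}_i$ is principal.
\end{proof}

Let $K'$ be the presentation with arrows $e:w_2\to w_1$, $f:w_1\to w_0$ and $\rho:w_2\to w_0$, where $d\rho=fe$. It is quasi-isomorphic to $\NN_2$.

\begin{prop}\label{wild}
There is a presentation $B_0$, whose arrows include those of $K'$, with the following property. For every directed algebra $D$ containing $\NN_2$ as a full subcategory, there is a flat functor $\Phi:\DD(D)\to\DD(B_0)$ which commutes with restriction to $K'$ and such that
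$$\Ext^i_D(k_u,k_v)\longrightarrow\Ext^i_{B_0}(\Phi k_u,\Phi k_v)$$
is bijective for $i\leq3$ and injective for $i=4$.
\end{prop}

\begin{proof}
Let $(T_\tau)$ be a diagram of dg categories over a finite poset. Its Grothendieck construction has objects $(\tau,y)$ with $y\in T_\tau$. The morphisms $(\tau',y')\to(\tau,y)$ form the complex $T_\tau(y',y)$ if $\tau'\leq\tau$, and are zero otherwise. A module is a family of $T_\tau$-modules $M_\tau$ with compatible $T_{\tau'}$-linear maps $M_{\tau'}\to M_\tau$. The bar resolution relative to $\prod T_\tau$ gives
\begin{equation}\label{groth}
\RHom(M,N)=\Tot\prod_{\tau_0<\dots<\tau_q}\RHom_{T_{\tau_0}}(M_{\tau_0},N_{\tau_q}).
\end{equation}

In the situation of Lemma \ref{local}, number the basis of each member of $\PP$. The \emph{type} of a chain records the structure constants of its members, the matrices of the inclusions, and which member, if any, is the distinguished copy of $\NN_2$. All possible types form a finite poset $\mathcal T$ under passage to subchains, and $\mathcal T$ does not depend on $D$. The members of a chain have distinct dimensions. So a chain of type $\tau$ has exactly one subchain of each type $\tau'\leq\tau$.

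Let $c_\tau$ be the largest category in $\tau$. Put $T_\tau=c_\tau\otimes\Gamma^{\otimes\tau}$, with one factor $\Gamma$ for each member of $\tau$. For $\tau'\leq\tau$, define $T_{\tau'}\to T_\tau$ by the inclusion $c_{\tau'}\subseteq c_\tau$ and by inserting the object $o$ in the missing factors. The Grothendieck construction $\mathcal B$ of this diagram is a finite dimensional directed dg algebra, independent of $D$.

Given $D$, choose modules $L_c$ for $c\in\PP$ as in Lemma \ref{labels}, and identify $(L_c)_o$ with $k$. For a chain $\sigma$, put $L_\sigma=\bigotimes_{c\in\sigma}L_c$. Define
$$(\Phi M)_\tau=\bigoplus_{\sigma\text{ of type }\tau}M|_{\max\sigma}\otimes L_\sigma.$$
The structure map for $\tau'\leq\tau$ sends the summand of $\sigma'$ by the identity to the summand of each $\sigma$ containing $\sigma'$. This is a flat functor to $\DD(\mathcal B)$. At the type of the chain $\{\NN_2\}$ and the object $o$, it gives $M|_{\NN_2}$.

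Let $M$ and $N$ be simple $D$-modules. The term of \eqref{groth} for $\Phi M$, $\Phi N$ and $\tau_0<\dots<\tau_q$ is
$$\bigoplus_{\sigma_0,\sigma_q}\RHom_{c_{\tau_0}}(M|_{\max\sigma_0},N|_{\max\sigma'})\otimes\RHom(L_{\sigma_0},L_{\sigma'}),$$
where $\sigma_0,\sigma_q$ have types $\tau_0,\tau_q$ and $\sigma'$ is the subchain of $\sigma_q$ of type $\tau_0$. The first factor has cohomology in degrees $\geq0$. In degrees $\leq4$, the second factor contributes only the identity of $L_{\sigma_0}$, when $\sigma_0=\sigma'$. These contributions form the homotopy limit in Lemma \ref{local}(3), through which the map induced by $\Phi$ factors. Hence $\Phi$ is bijective on $\Ext^i(M,N)$ for $i\leq4$.

Finally, since $\mathcal B$ is directed, it has a free model with finitely many arrows which extends $K'\to\NN_2$. Let $B_0$ be generated by the arrows of degrees $\leq3$. By \eqref{cells}, the discarded arrows give cells of degrees $\geq5$. So restriction to $B_0$ is bijective on $\Ext^i(\Phi M,\Phi N)$ for $i\leq3$ and injective for $i=4$.
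\end{proof}

\subsection{Templates}

\begin{defi}
A \textbf{template} is a presentation $B$ with a vertex $o$, three loops $e,f,\rho$ at $o$ generating a copy of $K$, and a set of further arrows of degree $0$, called \textbf{parameters}. A \textbf{program} $W$ assigns a size $d_u\geq0$ to each vertex, with $d_o=1$, and an integer matrix of the corresponding size to each parameter. We write $B(W)$ for the presentation with one vertex obtained by substituting these matrices for the parameters, and matrices of independent generators for all other arrows. It contains $K$.
\end{defi}

\begin{prop}\label{template}
There is a template $B$ with the following properties.
\begin{enumerate}
\item The arrows other than $e,f,\rho$ and the parameters come in pairs of parallel arrows whose degrees have opposite parity.
\item For every balanced presentation $R$ with one vertex and every triple $\Sigma$ over $R$, there are a program $W$ and a homological epimorphism $B(W)\to R$ whose restriction to $K$ defines $\Sigma$.
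\end{enumerate}
\end{prop}

\begin{proof}
In Steps 1 to 3 we construct, for a given pair $(R,\Sigma)$, a homological epimorphism $\varphi:S\to R$ of a special form. In Step 4 we describe a template which produces all presentations of that form.

\emph{Step 1.} Take $D$ and $J$ from Proposition \ref{compact}, and $\Phi$ from Proposition \ref{wild}. Then $\ZZ(\Phi)$ is a finite complex of projective $D$-bimodules in degrees $\leq5$. By \eqref{hom}, it has no nonzero map to $\Hom_k(k_u,k_v)[i]$ for $i\leq4$. So its minimal projective resolution is concentrated in degree $5$. Since $J$ is an embedding, $\ZZ(\Phi J)$ is the base change of $\ZZ(\Phi)$ to $R$. Thus $\ZZ(\Phi J)\cong(R^e)^s[5]$ for some $s$.

Describe $\Phi J$ by matrices over $R$, with sizes $d_u$. At the three vertices of $K'$ we have $d_u=1$. Let $S$ be the presentation with one vertex obtained from $B_0$ by replacing each arrow with a matrix of independent generators of that size. Let $\varphi:S\to R$ be the specialization. The arrows of $K'$ give a copy of $K$ in $S$, on which $\varphi$ defines $\Sigma$.

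The cell bimodules $\CC(\Phi J)$ and $\CC(\varphi)$ have the same cells in positive degrees. In degree $0$ the first has $\sum d_u^2$ cells and the second has one. Sending the diagonal cells to this one and the others to zero gives a surjection $\CC(\Phi J)\to\CC(\varphi)$ over $R$, with free kernel $(R^e)^g$. We get a triangle $(R^e)^g[1]\to\ZZ(\Phi J)\to\ZZ(\varphi)$, whose first map is zero for degree reasons. Hence
$$\ZZ(\varphi)\cong(R^e)^g[2]\oplus(R^e)^s[5].$$

\emph{Step 2.} Adjoin to $S$ generators $y_i$ of degree $0$ that map to the generators of $R$ of degree $0$. By Lemma \ref{hurewicz}(2) this only increases $g$. Now $\varphi$ is onto in degree $0$. By Lemma \ref{hurewicz}(1), a basis of the summand $(R^e)^g[2]$ lifts to $H_1(\cone\varphi)$. Adjoin the corresponding generators $r_i$ of degree $1$. Then $\ZZ(\varphi)\cong(R^e)^s[5]$.

\emph{Step 3.} The standard resolution of $R$ has cells in degrees $\leq4$, so the map $R\to\ZZ(\varphi)$ is zero. Therefore the triangle $(R^e)^s[4]\to\CC(\varphi)\to R$ splits. Represent a retraction by a chain map $\pi:\CC(\varphi)\to(R^e)^s[4]$. It vanishes on the cells of degrees $<4$. On the cell of a generator $x$ of degree $3$, its value has the form $\sum_l\varphi(p_l)\,\varepsilon_{i_l}\,\varphi(q_l)$, where $p_l,q_l\in S$ have degree $0$ and $\varepsilon_1,\dots,\varepsilon_s$ is the standard basis.

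Adjoin generators $w_1,\dots,w_s$ of degree $2$ with $dw_i=0$ and $\varphi(w_i)=0$, and replace each such $dx$ by
$$dx+\sum_lp_lw_{i_l}q_l.$$
Generators of degree $3$ occur in no differential, so we still have $d^2=0$, and $\varphi$ is still a morphism. The new $\CC(\varphi)$ is the homotopy fibre of $\pi$, and it maps quasi-isomorphically to $R$. Thus $\varphi$ is now a homological epimorphism. By Remark \ref{euler}, $\chi(S)=0$.

\emph{Step 4.} Identify the three vertices of $K'$ in $B_0$ and call the result $o$. Apart from the parameters, $B$ has the following arrows.
\begin{itemize}
\item[(a)] The arrows of $B_0$, and an arrow $w$ of degree $2$ from $o$ to a new vertex.
\item[(b)] A parallel partner for each arrow in (a) other than $e,f,\rho$. It has degree $0$ if that arrow is odd and degree $1$ if it is even. We also add two parallel arrows $y,r$ of degrees $0,1$ from $o$ to a new vertex.
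\item[(c)] Three parallel pairs between new vertices: $z,z'$ of degrees $0,1$, loops $j,j'$ of degrees $0,1$, and $v,v'$ of degrees $2,3$.
\end{itemize}
In the following formulas each symbol $*$ stands for a different parameter. We set $dw=dv=0$ and
\begin{align*}
dz'&=z-{*}z{*}-\textstyle\sum_a{*}a{*},&&\text{summed over the arrows of degree $0$ in (a) and (b)},\\
dj'&=({*}+{*}z{*})j-1,\\
dv'&=v-{*}v{*}-{*}w{*},\\
da&={*}j{*}&&\text{for the arrows of degree $1$ in (b)},\\
da&=d_{B_0}a+({*}j{*})v({*}j{*})&&\text{for the arrows of degree $3$ of $B_0$}.
\end{align*}
The other arrows of $B_0$ keep their differentials. Then $d^2=0$, property (1) holds, and $B$ does not depend on $R$.

It remains to choose a program that produces $S$. The generators in (a) are those of Steps 1 and 3. We distribute the $y_i$ and the $r_i$ among the entries of the arrows in (b). After adding to $S$ some contractible pairs $dr_i=y_i$, there are enough of them to fill all the partners. Since $\chi(S)=\chi(K)=0$, equally many $y_i$ and $r_i$ are left over, and these fill the columns $y$ and $r$.

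Let $X$ be the block diagonal matrix formed by the arrows of degree $0$ in (a) and (b). Choose nilpotent block shifts for the parameters around $z$, and let $\sum{*}a{*}$ be $X$ placed in the first block. Then the equation $dz'=0$ has the unique solution $z=\operatorname{diag}(X,\dots,X)$, with as many blocks as we wish. The entries of $dz'$ can replace those of $z$ as free generators. Hence dividing by the entries of $z'$ and $dz'$ is a quasi-isomorphism. In the same way we eliminate $v$ and $v'$, and obtain $v=\operatorname{diag}(w,\dots,w)$.

Now $\ell={*}+{*}z{*}$ can be any square matrix whose entries are integer affine linear forms in the generators of $S$ of degree $0$. Every monomial, divided by an integer that is nonzero in $k$, is a corner entry of the inverse of a bidiagonal matrix of this kind with invertible constant diagonal. Let $\ell$ be block diagonal, with one such block for each occurrence of a monomial in the $dr_i$, $p_l$ and $q_l$. The entries of $dj'=\ell j-1$ can replace those of $j$ as free generators. So we eliminate $j$ and $j'$, and obtain $j=\ell^{-1}$.

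The remaining parameters select and add up these corner entries. We choose them so that the expressions ${*}j{*}$ give the $dr_i$ and the coefficients $p_l,q_l$, using one block of $v$ for each term $p_lw_{i_l}q_l$. This gives a quasi-isomorphism $B(W)\to S$ which is the identity on $K$.
\end{proof}

\subsection{Rigid programs and the universal algebra}

We now realize every program by a module without self-extensions over one fixed presentation.

\begin{lema}\label{rigid}
Let $Q$ be a finite quiver. There is a presentation $\Delta$ with arrows of degrees $0$ and $1$, whose vertices include those of $Q$, together with a linear functor $kQ\to\Delta$ that is the inclusion on vertices, with the following property. Every representation of $Q$ by integer matrices is, over $\bar k$, the restriction of a finite dimensional $\Delta$-module $V$, concentrated in degree $0$, with $\RHom_\Delta(V,V)=\bar k$.
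\end{lema}

\begin{proof}
Subdivide each arrow into three and factor the matrices accordingly. We may then assume that all matrix entries lie in $\{0,1,-1\}$, that there are no loops, and that two vertices are joined by at most one arrow.

Let $q(t)=t^p-t$ in characteristic $p$, and $q(t)=t-1$ in characteristic $0$. Choose $\lambda_0=1,\lambda_1,\lambda_2,\ldots$ in $\bar k$ with $q(\lambda_{i+1})=\lambda_i$. These elements are distinct and different from $q(\lambda_0)=0$.

Add five vertices $\alpha,\omega,+,-,\circ$ to those of $Q$. The arrows of $\Delta$ of degree $0$ are the components of four elements $x,g,h,u$. Each of $x$ and $g$ has one component for every ordered pair of vertices, $h$ has one loop at every vertex, and $u$ has one arrow from every vertex to $\alpha$. The arrows of degree $1$ have as differentials the components of
$$xh-q(h)x,\qquad h1_\alpha-1_\alpha,\qquad u(1-x)(1-1_\omega),\qquad u1_\alpha-1_\alpha,\qquad g-xgx-u(1_+-1_-).$$
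The first and the last expression have a component for every pair of vertices. The second and the fourth have one component each, and the third has one for every vertex other than $\omega$. An arrow $s\to t$ of $Q$ is sent to $1_tg1_s$.

Let a representation of total dimension $N$ be given. Let $V$ have basis $v_0,\dots,v_n$, where $n=2^{N+1}$. We assign each $v_i$ to a vertex as follows.
\begin{itemize}
\item $v_0$ goes to $\alpha$, and $v_n$ goes to $\omega$.
\item $v_2,v_4,\dots,v_{2^N}$ are the basis vectors of the representation.
\item For $1\leq a<b\leq N$, the vector $v_{2^a+2^b}$ goes to $\pm$ if the matrix entry joining $v_{2^a}$ and $v_{2^b}$ is $\pm1$.
\item All other vectors go to $\circ$.
\end{itemize}
Put $c_i=\pm1$ if $v_i$ is at $\pm$, and $c_i=0$ for all other $i\geq0$. With $v_{n+1}=0$, define
$$xv_i=v_{i+1},\qquad hv_i=\lambda_iv_i,\qquad uv_i=v_0,\qquad gv_j=\sum_ic_{i+j}v_i.$$
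All the relations hold, and $V$ restricts to the given representation.

The complex $\RHom_\Delta(V,V)$ has three terms, indexed by the vertices, the arrows of degree $0$ and the arrows of degree $1$. Its second differential is the linearization of the relations. The map $\delta g\mapsto\delta g-x\,\delta g\,x$ is bijective, because $x$ is nilpotent. The linearization of the third and fourth relations with respect to $u$ is also bijective. So we may discard $g$, $u$ and their relations.

The remaining complex has Euler characteristic $1$. Its $H^0$ is $\bar k$, since an endomorphism commuting with $h$ and $x$ is a scalar. The map $\delta x\mapsto\delta x\,h-q(h)\,\delta x$ multiplies the entry $(i,j)$ by $\lambda_j-q(\lambda_i)$, which vanishes only for $i=j+1$. A diagonal $\delta h=(\mu_i)$ contributes $\mu_j\pm\mu_{j+1}$ to the entry $(j+1,j)$, because $q'=\mp1$, and it contributes $\mu_0$ to the second relation. Hence $H^2=0$, and therefore $H^1=0$.
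\end{proof}

\begin{teo}\label{universal}
There is a balanced presentation $U$ with one vertex, together with a triple $\Sigma_U$, that has the following property. Let $T$ be a balanced dg algebra over $k$ and $\Sigma$ a triple over $T$. After extension of scalars to $\bar k$, there are an embedding $\Psi:\DD(T)\to\DD(U)$ and an integer $n\geq1$ such that, as complexes,
$$\Psi M\simeq M^n\qquad\text{and}\qquad\Sigma_U(\Psi M)\simeq\Sigma(M)^n.$$
\end{teo}

\begin{proof}
Let $B$ be the template of Proposition \ref{template}. Apply Lemma \ref{rigid} to the quiver formed by its vertices and parameters. Let $P$ be obtained from $K\otimes\Delta$ by adjoining the paired arrows of $B$. In their differentials we read each parameter as an element of $1\otimes\Delta$, and we read $e,f,\rho$ as elements of $K\otimes1_o$. The morphism $K=K\otimes1\to P$ defines a triple $\Sigma_P$.

Let $(T,\Sigma)$ be given. By Proposition \ref{wall} we may assume that $T$ is a presentation with one vertex. Choose a program $W$ and a homological epimorphism $B(W)\to T$ as in Proposition \ref{template}, and let $V$ be the module of Lemma \ref{rigid} for $W$. For a dg $B(W)$-module $M$, the complex $M\otimes V$ is a dg $P$-module on which the paired arrows act by their matrices. This defines a flat functor with $\Sigma_P(M\otimes V)=\Sigma(M)\otimes V$.

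By \eqref{cells}, this functor identifies the cones of the two restriction maps
\begin{align*}
\RHom_{B(W)}(M,N)&\longrightarrow\RHom_K(M,N),\\
\RHom_P(M\otimes V,N\otimes V)&\longrightarrow\RHom_{K\otimes\Delta}(M\otimes V,N\otimes V).
\end{align*}
It also identifies their targets, because $\RHom_\Delta(V,V)=\bar k$. So it is an embedding, and so is its composite with restriction along $B(W)\to T$.

The tensor product of the standard resolutions of $K$ and $\Delta$ has cells in degrees $\leq4$. It has equally many even and odd cells $u\to v$, because $\chi(K)=0$. Adjoining the paired arrows preserves both properties. The algebra $H_0P$ is finitely presented. The case $T=K$ provides a nonzero finite dimensional module over $\bar k$, and hence one over $k$. So $P$ is balanced. Take a quasi-isomorphism $U\to P$ from Proposition \ref{wall} and transport $\Sigma_P$ to $U$.
\end{proof}

\section{Applications to Gorenstein symmetry and Igusa-Todorov functions}

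\subsection{An algebra which is Gorenstein on one side only}

For a complex $M$ we write $\|M\|$ for the total dimension of its homology.

\begin{prop}\label{functor}
Let $k$ be a prime field. There are a directed $\bar k$-algebra $E$ with $\gl E\leq4$ and a finite dimensional bimodule $C$ such that $F=C\Lt_E-$ has the following properties on $\DD^b(\operatorname{mod}E)$.
\begin{enumerate}
\item If $M$ is a module, then $FM$ has homology only in degrees $0$ and $1$.
\item $\RHom_E(F^2M,N)\to\RHom_E(F^3M,FN)$ is an isomorphism for all $M$ and $N$.
\item $F$ kills no nonzero object, and no nonzero object lies in the essential image of every power of $F$.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Proposition \ref{compact} to $(U,\Sigma_U)$ to obtain $D$, $J$ and $\YY$. Using complexes in degrees $1$ and $0$, put
$$E=D[D\xrightarrow{1}D],\qquad D'=D[D\to0].$$
Both have global dimension $\leq4$ by \eqref{gldim}. An $E$-module is a $D$-module $M$ with linear maps $M\xrightarrow{\alpha}W_1\xrightarrow{\beta}W_0$. A $D'$-module is the same data with $\beta\alpha=0$.

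\emph{A doubling functor.} The map $\beta:1_{w_1}E\to1_{w_0}E$ is injective, and its cokernel $S$ is simple. The right module $1_DE\oplus1_{w_0}E\oplus S$ has projective dimension $1$. It has no self-extensions, because $\beta:X1_{w_0}\to X1_{w_1}$ is onto for each of its three summands $X$. Hence it is a tilting module, and its endomorphism algebra is $D'$. Tensoring with it gives an equivalence
$$\theta:\DD(E)\to\DD(D'),\qquad(M\to W_1\to W_0)\longmapsto(M\to W_0\to\cone\beta).$$
Let $\iota:\DD(D)\to\DD(E)$ send $M$ to $(M\xrightarrow{1}M\to0)$. It is induction followed by extension by zero at a sink, so it is an embedding. The three components of $\theta\iota M$ are quasi-isomorphic to $M$, $0$ and $M[1]$, and their total complex is acyclic. In particular $\|\theta\iota M\|=2\|M\|$.

Enlarge $\YY$ by the complexes $1_{w_1}D'$ and $1_DD'\to1_{w_1}D'\to1_{w_0}D'$. This gives a test set $\YY'$ for $D'$, and
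\begin{equation}\label{one}
\theta\iota(\YY^\perp)\subseteq\YY'^\perp.
\end{equation}
The elements $e=\alpha+1_{w_0}$ and $f=\beta+1_D$ of $D'$ satisfy $fe=0$, so they define a triple $\Sigma'$. On $(M\to W_1\to W_0)$, the complex $\Sigma'$ is the direct sum of $\Tot(M\to W_1\to W_0)$, two shifts of $W_1$, and two contractible complexes. Therefore
\begin{equation}\label{two}
\Sigma'(\theta\iota M)\text{ is acyclic for every }M.
\end{equation}

\emph{Returning to $D$.} Apply Lemma \ref{balancing} to $(D',\YY')$. We obtain a balanced presentation $T\to D'$ over $k$ and a lift of $\Sigma'$. Now extend scalars to $\bar k$, and let $\Psi$ be given by Theorem \ref{universal}. Consider the flat functor
$$G:\DD(D')\longrightarrow\DD(T)\xrightarrow{\ \Psi\ }\DD(U)\xrightarrow{\ J\ }\DD(D).$$
By Lemma \ref{balancing}, Theorem \ref{universal} and Proposition \ref{compact}, it has the following properties.
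\begin{itemize}
\item[(i)] $G$ induces an isomorphism on $\RHom(M,N)$ whenever $M\in\YY'^\perp$.
\item[(ii)] If $\Sigma'(M)$ is acyclic, then $GM\in\YY^\perp$.
\item[(iii)] $\|GM\|\geq\|M\|$.
\end{itemize}

Put $F=\iota G\theta$. It is the derived tensor product with the complex of bimodules $FE$. Since $\theta E$ is a module and $G$ and $\iota$ are flat, $FE$ is quasi-isomorphic to a finite dimensional bimodule $C$. Property (1) holds because the tilting module has projective dimension $1$.

By \eqref{two}, $\Sigma'(\theta FM)$ is acyclic for every $M$. So $G\theta FM\in\YY^\perp$ by (ii), and $\theta F^2M\in\YY'^\perp$ by \eqref{one}. Property (2) now follows from (i), since $\theta$ and $\iota$ are fully faithful.

Finally, $\|\theta FM\|=2\|G\theta M\|\geq2\|\theta M\|$ by (iii). Hence $\|\theta F^bM\|\geq2^b$ for every nonzero $M$ and every $b$. This gives (3).
\end{proof}

\begin{teo}\label{main}
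Over every field there is a finite dimensional algebra $A$ with $\id(A)\leq8$ and $\id(A^{op})=\infty$.
\end{teo}

\begin{proof}
First let $A=E\ltimes C$ over $\bar k$, with $E$ and $C$ as in Proposition \ref{functor}. By property (2), $\Theta^a$ is an isomorphism for $a\geq2$. For a simple module $M$, the complex $\RHom_E(M,\cone\Theta^a)$ is the cone of
$$\RHom_E(F^aM,E)\longrightarrow\RHom_E(F^{a+1}M,C).$$
By property (1) and $\gl E\leq4$, it has no cohomology above degree $a+5$. So $\id_E(\cone\Theta^a)+a+1\leq2a+6$ for $a=0,1$. Theorem \ref{my} gives $\id(A)\leq8$.

Suppose that $\id(A^{op})<\infty$. Apply Theorem \ref{my} to right modules, with $F'=-\Lt_EC$. For some $a$, the map
$$\RHom(F'^aX,Y)\longrightarrow\RHom(F'^{a+1}X,F'Y)$$
is an isomorphism for $X=Y=E$. Since $E$ has finite global dimension, it is an isomorphism for all $X,Y\in\DD^b(\operatorname{mod}E^{op})$.

Vector space duality turns $F'$ into the right adjoint $F^\natural=\RHom_E(C,-)$ of $F$. So $F^\natural$ is bijective on $\Hom(N,(F^\natural)^aM)$ for all $M,N\in\DD^b(\operatorname{mod}E)$. By adjunction, the counit $FF^\natural N\to N$ induces bijections
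$$\Hom(F^aN,M)\longrightarrow\Hom(F^{a+1}F^\natural N,M).$$
Thus $F^aN\cong F^{a+1}F^\natural N$ for all $N$. By iteration, $F^aE$ lies in the essential image of every power of $F$. This contradicts property (3). Hence $\id(A^{op})=\infty$.

The algebra $A$ is defined over a finite extension of $k$. The two selfinjective dimensions are unchanged by extension of the ground field, and they do not depend on the field over which a given ring is regarded as an algebra. So we obtain an example over the prime field $k$, and then over every field containing $k$.
\end{proof}

\begin{obs}\label{li}
The argument of \cite{Li} uses its Corollary 2.5. That statement says that if $\mathcal X$ is a set of $\Lambda$-modules containing $\Lambda$, then each simple module in ${}^\perp(\mathcal X^\perp)$ is a summand of a member of $\mathcal X$, where orthogonals are taken with respect to $\Ext^1$. It fails for $\Lambda=k[x]/(x^3)$ and $\mathcal X=\{\Lambda,\,k[x]/(x^2)\}$. Indeed, $\Lambda\oplus k$ is an extension of $k[x]/(x^2)$ by itself, so $k\in{}^\perp(\mathcal X^\perp)$.
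\end{obs}

\subsection{Igusa-Todorov dimensions of one-sided Gorenstein algebras}

Let $A$ be a finite dimensional algebra over an arbitrary field, with $\id(A)=n<\infty$ and $\id(A^{op})=\infty$. Then $n\geq1$, and the injective cogenerator $I$ dual to $A_A$ has infinite projective dimension.

Put $A_0=A$. Let $A_1$ be the one-point extension of $A$ by $I$, with new simple module $S_1$. For $m\geq2$, let $A_m$ be the one-point extension of $A_{m-1}$ by $S_{m-1}$, with new simple module $S_m$. Thus $\Omega S_1=I$ and $\Omega S_i=S_{i-1}$.

\begin{teo}\label{tails}
For every $m\geq0$:
\begin{enumerate}
\item $\id(A_m)=n+m$.
\item $\fin(A_m^{op})=\infty$.
\item $\fidim(A_m)\leq n+1$ and $\psidim(A_m)\leq2n+1$.
\end{enumerate}
\end{teo}

\begin{proof}
An $A$-module $X$ has the same minimal projective resolution over $A$ and over $A_m$. So for every $A_m$-module $Y$ we have
\begin{equation}\label{ext}
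\Ext^j_{A_m}(X,Y)=\Ext^j_A(X,1_AY),\qquad\Ext^j_{A_m}(S_i,Y)=\Ext_A^{j-i}(I,1_AY)\quad(j>i).
\end{equation}
We also note that an $A$-module $N$ of finite injective dimension $d\geq1$ satisfies $\Ext_A^d(I,N)\neq0$, because the last epimorphism in its minimal injective resolution does not split.

(1) We have $1_AA_m=A\oplus I$ for $m\geq1$. By \eqref{ext}, $\Ext^j_{A_m}(-,A_m)$ vanishes on all simple modules for $j>n+m$, and it does not vanish on $S_m$ for $j=n+m$.

(2) The $A$-module $\Omega^jI$ has finite injective dimension, because $I$ and the projective modules do. This dimension is at least $j$, since $\pd I=\infty$ gives $\Ext_A^j(I,\Omega^jI)\neq0$. So there are $A$-modules of arbitrarily large finite injective dimension. By \eqref{ext}, the same modules show this for $A_m$. Now take duals.

(3) The radical of a projective $A_m$-module is the direct sum of an $A$-module and copies of the $S_i$. These two parts have no composition factor in common, so every syzygy has the same form. Let
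$$x=y+\sum_{i=1}^la_i[S_i]\in K_0(A_m),\qquad y\in K_0(A),\quad a_l\neq0.$$
We claim that $\Omega^jx\neq0$ for every $j$. Choose an $A$-module $N$ of finite injective dimension $d>j$. The additive function $\dim\Ext_{A_m}^{d+l}(-,N)$ on $K_0(A_m)$ factors through $\Omega^j$. By \eqref{ext} it vanishes on $K_0(A)$ and on the $S_i$ with $i<l$, but not on $S_l$. This proves the claim.

Now let $M$ be an $A_m$-module, and consider the subgroup generated by the summands of $\Omega M$. By the claim, an element of it which is killed by a power of $\Omega$ lies in $K_0(A)$. By Proposition \ref{it}(3), it is then killed by $\Omega^n$. Hence $\phi(\Omega M)\leq n$. In particular, each summand of a syzygy has projective dimension either infinite or at most $n$. Therefore $\psi(\Omega M)\leq2n$, and Proposition \ref{it}(2) finishes the proof.
\end{proof}

To obtain Theorem C, start from the algebra of Theorem \ref{main}, whose selfinjective dimension is at most $8$, and choose $m$ so that $\id(A_m)$ takes the prescribed value. The bounds $9$ and $17$ follow from Theorem \ref{tails}(3). By Theorem \ref{tails}(2) and Proposition \ref{it}, all four dimensions of $A_m^{op}$ are infinite.

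\end{document}
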